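\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\let\Im\undefined
\let\Re\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title{Resonant Delocalization and the Mobility Edge\\ on Graphs with Loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
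We locate the Anderson transition of the operator $T+\lambda V$, in the limit of large degree $K$, on graphs with many short loops. For \emph{iid} potentials of density $\varrho$, at disorder $\lambda=gK\log K$ and energy $\lambda\epsilon$, the deciding quantity is $q=4\varrho(\epsilon)/g$. For $q<1$ we prove exponential dynamical localization on every graph of degree at most $K$. For $q>1$ we prove resonant delocalization on the Cayley graphs of right-angled Coxeter groups. If these are uniformly non-amenable, as are hyperbolic square lattices and products of trees, the spectrum changes at $q=1$ from pure point to purely absolutely continuous. On the hypercube $\{0,1\}^d$ the eigenfunctions change from occupying one site to occupying at least $2^{Dd}$ sites, where $D\to1$ as $q\downarrow1$. On $\Z^d$ a particle stays at its initial site for $q<1$ and spreads over a volume exponential in $d$ for $q>1$; absolutely continuous spectrum is not established there.
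\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

\subsection{The article's topic}

This article concerns the phase diagram of the random operators
\be\label{eq:H}
H=T+\lambda V
\ee
in $\ell^2(\G)$, where $\G$ is a graph of large degree $K$, $T$ is its adjacency operator, and the values of $V$ are independent with a common density $\varrho$. Since Anderson's work \cite{An}, the transition between localized and extended states has been expected at a disorder of order $K\log K$. We therefore write the disorder and the energy as
\be\label{eq:scaling}
\lambda=gK\log K,\qquad E=\lambda\epsilon,\qquad\text{and set}\qquad q(\epsilon):=\frac{4\varrho(\epsilon)}{g}.
\ee
On regular trees the transition is known to occur asymptotically at $q=1$ \cite{Ba,AL}. It is driven there by the resonances between distant sites which were identified by Aizenman and Warzel \cite{AW13}. The proofs use the factorization of the Green function and the independence of the branches, both of which are lost when the graph has loops. We show that the mechanism and the threshold survive. The main points are the following.
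\begin{enumerate}
\item Exponential dynamical localization holds for $q<1$ on \emph{every} graph of degree at most $K$, in particular on $\Z^d$ in high dimension.
\item For $q>1$ resonances delocalize the states on a class of graphs which includes hyperbolic square lattices, products of trees, the hypercube and $\Z^d$. This is proven down to an energy resolution which is given explicitly by the return probabilities of the simple random walk.
\end{enumerate}
The observation behind the second point is that a chain of resonances which leads to a comparatively strong absorber can be traced, step by step, from its other end. Different chains of this kind therefore nearly exclude each other. If $q>1$ and the absorption is negligible, the sum of their probabilities would be too large for that. The consequences depend on the graph.
\begin{enumerate}\setcounter{enumi}{2}
\item On the uniformly non-amenable graphs of the class, $q=1$ is the asymptotic location of a mobility edge between pure point and purely absolutely continuous (\emph{ac}) spectrum.
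\item On the hypercube, the configuration space of $d$ spins, the fractal dimension of the eigenfunctions jumps at $q=1$ from $0$ to $1$.
\item On $\Z^d$, as $d\to\infty$, a particle remains at its initial site if $q<1$, and it leaves every set of $e^{cd}$ sites if $q>1$.
\end{enumerate}

\subsection{Past results and the questions settled here}

\subsubsection{The localization threshold}

The fractional moment method \cite{AM,Ai} proves localization for $\lambda$ above a multiple of $K\log K$. Its sharpest form on $\Z^d$ is due to Schenker \cite{Sch}, who reached the upper estimate of \cite{An}. Asymptotically this is the condition $g>2e\|\varrho\|_\infty$. The smaller constant $4$ appears in the self-consistent theory of Abou-Chacra, Anderson and Thouless \cite{AAT}. It was confirmed on trees by Bapst \cite{Ba}, who notes that it also agrees with Anderson's heuristic best estimate. Aggarwal and Lopatto \cite{AL} proved that on trees of large degree the two regimes are separated by isolated mobility edges, and Liu and Lopatto \cite{LL} treated random regular graphs, which are locally trees. For numerical work on $\Z^d$ in high dimension see \cite{TBT}. Point 1 replaces $2e$ by $4$ without any assumption on the geometry. By point 3 this constant cannot be lowered.

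\subsubsection{Delocalization in the presence of loops}

In \cite[Section 2.5]{AW13} the question is raised whether resonant delocalization operates on hyperbolic graphs with loops and on hypercubes of growing dimension. The question is taken up again in \cite{AW16}, which gives a conditional criterion for general graphs. Resonances were also analyzed on the complete graph \cite{ASW}. On the hypercube with Gaussian $\varrho$, \eqref{eq:H} is the quantum random energy model. Its low energy states were described by Manai and Warzel \cite{MW}, and a many-body localization transition was predicted in \cite{LPS,BLPS}.

Two recent results on \emph{ac} spectrum concern a different regime. Becker and Oltman \cite{BO} established it on the hyperbolic square lattice at weak and moderate disorder. The preprint \cite{OA} establishes it on $\Z^d$, $d\ge3$, for sufficiently small $\lambda$. Neither locates the transition. Points 3 and 4 answer the two questions of \cite{AW13} at high connectivity, with the sharp threshold.

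\section{Statement of the main results}

\subsection{The setup}

We consider the operator \eqref{eq:H} under the following assumptions.
\begin{enumerate}[A:]
\item $\G$ is a connected graph, finite or infinite, whose degrees are at most $K$.
\item The variables $V(x)$ are \emph{iid}, with a density $\varrho(v)\le C_\varrho/(1+v^2)$ which is continuous apart from finitely many jumps. At a jump, $\varrho$ is assigned the larger of its one-sided limits.
\item $\lambda=gK\log K$ with $g>0$ fixed, and $I\subset\R$ is a fixed compact interval.
\end{enumerate}
The uniform, Gaussian and Cauchy distributions are included. We write $q_I:=\max_{\epsilon\in I}q(\epsilon)$. For delocalization we add:
\begin{enumerate}[A:]\setcounter{enumi}{3}
\item $\G$ is the Cayley graph of a right-angled Coxeter group with $K$ generators. That is, the defining relations say that each generator is an involution and that certain pairs of generators commute. The identity is denoted by $0$.
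\end{enumerate}
Each commuting pair produces a square at every vertex. If no pair commutes, $\G$ is a regular tree. If all pairs commute, it is the hypercube $\{0,1\}^d$ with $d=K$. If the commuting pairs form a cycle, it is the hyperbolic lattice $\{4,K\}$, in which $K$ squares meet at each vertex. The class is closed under Cartesian products, and so it contains $\Z^d$, with $K=2d$.

We denote the Green function by $G(x,y;\zeta):=\langle\delta_x,(H-\zeta)^{-1}\delta_y\rangle$, and set
\[
P:=T/K,\qquad p_k(x,y):=\langle\delta_x,P^k\delta_y\rangle .
\]
\emph{All statements are made for $K$ sufficiently large.} This lower bound on $K$, and all constants, may depend on $\varrho,g,I$ and on the number $q$ which appears below. They are uniform in $K$, in the graph, and in the spectral parameter.

\subsection{The localization criterion}

The eigenfunction correlator $Q(x,y;J)$ is the total variation, over $J\subset\R$, of the spectral measure of $H$ associated with $\delta_x$ and $\delta_y$. It dominates $\sup_t|\langle\delta_x,e^{-itH}\one_J(H)\delta_y\rangle|$.

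\begin{theorem}\label{thm:loc}
Under Assumptions A--C, if $q_I<1$ there are $\mu>0$ and $C<\infty$ such that for all $x\in\G$:
\be\label{eq:loc}
\sum_y e^{\mu\dist(x,y)}\,\E\,Q(x,y;\lambda I)\le C,\qquad
\sum_{y\ne x}\E\,Q(x,y;\lambda I)^2\le\frac{C}{\log K}.
\ee
In particular, the spectrum in $\lambda I$ is almost surely pure point. If $g>4\|\varrho\|_\infty$, the entire spectrum is almost surely pure point.
\end{theorem}

\subsection{The complementary delocalization criterion}

The geometry at large distances enters through a single number:
\be\label{eq:etaq}
\eta_q:=\inf_{k\in\mathbb N}\ q^{2k}\,p_{2k}(0,0).
\ee

\begin{theorem}\label{thm:deloc}
Under Assumptions A--D, suppose that $\varrho$ has no jump in $I$ and that, for some number $q$,
\be\label{eq:super}
1<q(\epsilon)<q\qquad\text{for all }\epsilon\in I.
\ee
Then there is $a\in(0,1)$ such that for all $E\in\lambda I$ and all $\eta\in(\eta_q,1]$:
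\be\label{eq:deloc}
\PP\Big(\Im G(0,0;E+i\eta)\ge e^{-(\log K)^3}\Big)\ge1-K^{-a}.
\ee
\end{theorem}

One always has $\eta_q\le e^{-cK}$, see \eqref{eq:etaexp}. Thus \eqref{eq:deloc} reaches far beyond the resolution at which localized states would make $\Im G$ typically proportional to $\eta$.

\subsection{Implications for the phase diagram}

\begin{corollary}[Non-amenable graphs]\label{cor:ac}
Under the assumptions of Theorem~\ref{thm:deloc}, if $q\|T\|<K$, then almost surely $\lambda I\subset\sigma(H)$ and the spectrum in $\lambda I$ is purely absolutely continuous.
\end{corollary}

For any family of graphs in the class with $\|T\|\le\theta K$, $\theta<1$, the spectrum is therefore asymptotically pure point where $q(\epsilon)<1$ and purely \emph{ac} where $1<q(\epsilon)<1/\theta$. For products of $b$-regular trees, $b\ge3$, one has $\theta=2\sqrt{b-1}/b$. In the lattice $\{4,K\}$ each vertex has at most two neighbors closer to $0$, so that $\|T\|\le2\sqrt{2K}$, and the whole region $q(\epsilon)>1$ is covered.

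On the hypercube let $\psi_j$ be the normalized eigenfunctions, with eigenvalues $E_j$. Since $\|T\|/\lambda\to0$, the mean number of eigenvalues in $\lambda I$ is $2^d(\int_I\varrho+o(1))$. We measure concentration by
\[
m_N(\psi):=\max_{|U|\le N}\ \sum_{x\in U}|\psi(x)|^2 ,
\]
and write $h_2(b)=-b\log_2b-(1-b)\log_2(1-b)$.

\begin{corollary}[The hypercube]\label{cor:cube}
Let $\G=\{0,1\}^d$, and assume B and C.
\begin{enumerate}
\item If $q_I<1$, then $\ 2^{-d}\,\E\sum_{E_j\in\lambda I}\big(1-m_1(\psi_j)\big)\le C/\log d$.
\item Under the assumptions of Theorem~\ref{thm:deloc} there is $D>0$ such that
\[
2^{-d}\,\E\sum_{E_j\in\lambda I}m_{2^{Dd}}(\psi_j)\le Cd^{-a}.
\]
If $q_I<e$, this holds for every fixed $D<1-h_2(\frac12\log q_I)$.
\end{enumerate}
\end{corollary}

The last bound tends to $1$ as $q_I\downarrow1$. In this sense the transition leads directly from states on a single configuration to states of full dimension.

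\begin{corollary}[Spreading of wave packets]\label{cor:dyn}
Under the assumptions of Theorem~\ref{thm:deloc}, for $\eta\in(\eta_q,1]$ and $N:=\eta^{-1}e^{-2(\log K)^3}$:
\[
\E\ \sup_{t\ge1/\eta}\ \sup_{|U|\le N}\ \frac1t\int_0^t\big\|\one_Ue^{-i\tau H}\one_{\lambda I}(H)\delta_0\big\|^2d\tau\le CK^{-a}.
\]
On $\Z^d$ one can choose $\eta$ so that $N\ge\max\{e^{cd},(3\log q)^{-d/2}\}$.
\end{corollary}

For $q_I<1$, in contrast, \eqref{eq:loc} says that all but $O(1/\log K)$ of this wave packet remains at the origin at all times.

\subsection{Further comments}

\begin{enumerate}
\item We do not prove that the spectrum on $\Z^d$ is continuous for $q(\epsilon)>1$. Eigenfunctions with a localization volume larger than $N$ are not excluded. An argument which is uniform over the class D cannot exclude them, since the class contains the quasi one-dimensional graph $\Z\times\{0,1\}^{K-2}$.
\item The transition is located up to a factor $1+o(1)$ as $K\to\infty$. Nothing is claimed inside this window. We expect the upper restriction on $q$ in Corollary~\ref{cor:ac}, and the decrease of $D$ away from the edge, to be artifacts of the proof.
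\item For the quantum random energy model $\Gamma\sum_i\sigma_i^x+\sqrt d\,V$, with standard Gaussian $V$, Corollary~\ref{cor:cube} gives the critical transverse field at the energy $\epsilon\sqrt d$:
\[
\Gamma_c(\epsilon)=(1+o(1))\,\frac{\sqrt{2\pi}\,e^{\epsilon^2/2}}{4\sqrt d\,\log d}.
\]
Energies proportional to $d$ are not covered.
\end{enumerate}

\section{Basic properties of the Green function}

\subsection{Notation}

Unless stated otherwise, $\zeta=E+i\eta$ with $E\in\lambda I$ and $0<\eta\le1$, and the argument $\zeta$ is omitted. For $\Lambda\subset\G$, $G^\Lambda$ is the resolvent of the restriction of $H$ to $\ell^2(\Lambda)$, extended by zero. It is a symmetric matrix, and
\be\label{eq:ward}
\Im G^\Lambda=\eta\,(G^\Lambda)^*G^\Lambda,\qquad\text{in particular}\qquad\Im G^\Lambda(x,x)=\eta\,\|G^\Lambda\delta_x\|^2 .
\ee
We write $v_x:=\lambda V(x)$, and $u\sim x$ for neighbors. The spectral measure of $\delta_x$ is $\mu_x$. We use spectral averaging \cite{SW,AWb} in the following form: if the random function $F\ge0$ does not depend on $V(x)$, then
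\be\label{eq:specav}
\E\int F(E)\,\mu_x(dE)\le\frac{\|\varrho\|_\infty}{\lambda}\int\E F(E)\,dE .
\ee
In particular, $\E\Im G^\Lambda(x,x)\le\pi\|\varrho\|_\infty/\lambda\le1$.

\subsection{Removal of a site}

For $x\in\Lambda$ the quantities
\[
\sigma_x^\Lambda:=\zeta+\sum_{u,u'\sim x}G^{\Lambda\setminus x}(u,u'),\qquad
\xi^\Lambda(x,y):=\delta_{xy}-\sum_{u\sim x}G^{\Lambda\setminus x}(u,y)
\]
do not depend on $V(x)$. The Schur complement formula gives
\be\label{eq:rank1}
\begin{gathered}
G^\Lambda(x,x)=(v_x-\sigma^\Lambda_x)^{-1},\qquad G^\Lambda(x,y)=G^\Lambda(x,x)\,\xi^\Lambda(x,y),\\
G^\Lambda(y,y')=G^{\Lambda\setminus x}(y,y')+G^\Lambda(x,x)\,\xi^\Lambda(x,y)\,\xi^\Lambda(x,y').
\end{gathered}
\ee

\subsection{Removal of a path}

Let $\gamma=(\gamma_0,\dots,\gamma_r)$ be a geodesic path, and $\widehat G:=G^{\G\setminus\gamma}$. The following quantities depend only on the potential off $\gamma$:
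\begin{gather*}
\chi_l:=\delta_{\gamma_l}-\widehat G\,T\delta_{\gamma_l}\in\ell^2(\G),\qquad\chi_*:=\max_l\|\chi_l\|,\\
R_{jl}:=\sum_{u\sim\gamma_j,\ u'\sim\gamma_l}\widehat G(u,u'),\qquad
\bar R_{jl}:=\sum_{u\sim\gamma_j,\ u'\sim\gamma_l}|\widehat G(u,u')| .
\end{gather*}
On a tree the matrix $R$ is diagonal. Its off-diagonal entries express the effect of loops. Note that $|\chi_l(u)|\le\bar R_{jl}$ if $u\sim\gamma_j$ and $u\notin\gamma$. The effective operator on the path is
\[
M_{jl}:=(v_{\gamma_j}-\zeta)\,\delta_{jl}+\one_{|j-l|=1}-R_{jl},\qquad 0\le j,l\le r .
\]
By \eqref{eq:ward}, it decomposes into real symmetric matrices as
\be\label{eq:AB}
M=A-iB,\qquad B_{jl}=\eta\,\langle\chi_j,\chi_l\rangle .
\ee
For $-1\le j<r$ let $G_j$ be the Green function with $\gamma_0,\dots,\gamma_j$ removed, so that $G_{-1}=G$. Let $M_j$ and $A_j$ be the restrictions of $M$ and $A$ to the indices larger than $j$. Then, again by the Schur complement formula, for $l>j$ and $u\notin\gamma$:
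\be\label{eq:fesh}
G_j\delta_{\gamma_l}=\sum_{l'>j}(M_j^{-1})_{ll'}\,\chi_{l'},\qquad
G_j\delta_u=\widehat G\delta_u+\sum_{l>j}\chi_l(u)\,G_j\delta_{\gamma_l}.
\ee

\section{The localization criterion}

\subsection{A sharp subharmonicity bound}

Both of the main theorems rest on the following version of the inequality of Aizenman and Molchanov \cite{AM}. Its new feature is the value of $q$.

\begin{theorem}\label{thm:AM}
Under Assumptions A--C let $q>q_I$. There is $\nu\in(0,1]$ such that, with $s=1-\nu/\log\lambda$, for all $\Lambda\subset\G$, all $x,y\in\G$ and all $k_0\ge1$:
\be\label{eq:AM}
\E|G^\Lambda(x,y)|^s\le\frac CK\sum_{k<k_0}q^kp_k(x,y)+C\lambda\,q^{k_0}\sum_up_{k_0}(x,u)\,\E|G^\Lambda(u,y)|^s .
\ee
\end{theorem}

The gain comes from the fact that a value $|G(u,u)|>\lambda$ at a neighbor $u$ of $x$ is of little use as long as $G(x,x)$ has its typical size $1/\lambda$. The logarithmically divergent average over $v_u$ is thereby restricted to $\lambda^{-1}\le|v_u-\sigma_u|\lesssim\lambda$.

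\begin{proof}
Fix $q'\in(q_I,q)$, and let $\nu$, $L$ and the functions $w$, $w_L$ be those of Lemma~\ref{lem:cut} for $q'$. We drop the superscript $\Lambda$, fix $y$, and put $\alpha_x:=\sigma_x/\lambda$. For $x\in\Lambda$ define
\[
f(x):=\E\Big[|(v_x-\zeta)G(x,y)|^s;\ |G(x,x)|\le L/\lambda,\ |v_x-\zeta|\le L\lambda\Big]
=\E\big[|\xi(x,y)|^s\,w_L(\alpha_x)\big],
\]
and let $f=0$ off $\Lambda$. Since $\lambda^{-s}/(1-s)\le C/K$ and $w_L\ge cw$, Lemma~\ref{lem:basic} gives
\be\label{eq:fcomp}
cK\,\E|G(x,y)|^s\le f(x)\le L\lambda\,\E|G(x,y)|^s<\infty .
\ee
If $|G(u,u)|\le\lambda$ for all $u\sim x$, we use the equation $(v_x-\zeta)G(x,y)=\delta_{xy}-\sum_{u\sim x}G(u,y)$. Otherwise we only use $|v_x-\zeta|\le L\lambda$. This yields
\be\label{eq:split}
f(x)\le\delta_{xy}+\sum_{u\sim x}\E\big[|G(u,y)|^s;\ |G(u,u)|\le\lambda\big]+L\lambda\sum_{u\sim x}e_u,
\ee
where
\[
e_u:=\E\big[|G(x,y)|^s;\ |G(x,x)|\le L/\lambda,\ |G(u,u)|>\lambda\big].
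\]
By \eqref{eq:cut}, the first sum in \eqref{eq:split} is at most $q'(Pf)(x)$.

To estimate $e_u$ we integrate over $v_u$ first. The condition $|G(u,u)|>\lambda$ confines $v_u$ to an interval of length at most $2/\lambda$, on which its density is at most $Cw(\alpha_u)/\lambda$. By \eqref{eq:rank1},
\be\label{eq:pivot}
|G(x,y)|^s\le|G^{\Lambda\setminus u}(x,y)|^s+|G(x,u)|^s\,|\xi(u,y)|^s .
\ee
If the first term is not zero, then $G(x,y)=G^{\Lambda\setminus u}(x,y)\,(V(u)-\beta)/(V(u)-\alpha_u)$ for some $\beta$ which does not depend on $V(u)$. By Lemma~\ref{lem:basic} and \eqref{eq:fcomp}, this term contributes to $e_u$ at most
\[
C\lambda^{-2}\,\E\big[|G^{\Lambda\setminus u}(x,y)|^sw(\alpha_u)\big]\le C\lambda^{-2}\,\E|G(x,y)|^s\le C\lambda^{-2}K^{-1}f(x).
\]
For the second term, observe that $v_u\mapsto G(x,x)$ has derivative $-G(x,u)^2$. It is either constant or a fractional linear map, which sends $\R$ injectively into a circle. The part of a circle inside a disk of radius $L/\lambda$ has length at most $2\pi L/\lambda$. Hence
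\[
\int|G(x,u)|^2\,\one_{|G(x,x)|\le L/\lambda}\,dv_u\le2\pi L/\lambda .
\]
By H\"older's inequality on the interval of length $2/\lambda$, the second term in \eqref{eq:pivot} contributes at most
\[
\frac C\lambda\Big(\frac2\lambda\Big)^{1-s/2}\Big(\frac{2\pi L}\lambda\Big)^{s/2}\E\big[|\xi(u,y)|^sw(\alpha_u)\big]\le C\lambda^{-2}f(u).
\]
Altogether $f\le\delta_y+(q'+CK/\lambda)Pf+(C/\lambda)f$. Since $K/\lambda\to0$, this implies $f\le2\delta_y+qPf$. We iterate $k_0$ times and apply \eqref{eq:fcomp}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}

As $\varrho$ is upper semicontinuous, we may work with a slightly larger interval, and fix $q<1$ above its value of $q_I$. Letting $k_0\to\infty$ in \eqref{eq:AM}, we obtain for all $\Lambda$ and $x\in\Lambda$:
\be\label{eq:xi}
\E|\xi^\Lambda(x,y)|^s\le C\sum_{k\ge0}q^kp_k(x,y)=:\Phi(x,y).
\ee
The kernel $\Phi$ is symmetric, and $\sum_ye^{\mu\dist(x,y)}\Phi(x,y)\le C$ if $qe^\mu<1$. For finite $\Lambda$, \eqref{eq:xi} extends to real energies by Fatou's lemma.

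The passage to the correlator follows \cite{Ai}. Let $\Lambda$ be finite, let $J\supset\lambda I$ be an open interval within the enlarged range, and let $\pi_E$ be the projection on the eigenspace at $E$. Comparing residues in \eqref{eq:rank1} gives $\pi_E(x,y)=\pi_E(x,x)\,\xi(x,y;E)$ whenever $\pi_E(x,x)>0$. Moreover
\[
|\pi_E(x,y)|\le\tfrac12|\pi_E(x,y)|^s\big(\pi_E(x,x)^{1-s}+\pi_E(y,y)^{1-s}\big).
\]
Summing over $E\in J$ and using \eqref{eq:specav}, we get
\[
\E\,Q(x,y;J)\le\tfrac12\E\int_J|\xi(x,y)|^sd\mu_x+\tfrac12\E\int_J|\xi(y,x)|^sd\mu_y\le C\,\Phi(x,y).
\]
This is the first bound in \eqref{eq:loc}.

For the second one, write $Q(x,y;J)=\int_J|\xi(x,y)|\,d\mu_x$ and split the integral at $|\xi|=1$. Since $\int|\xi(x,y)|^2d\mu_x\le1$, the Cauchy--Schwarz inequality gives
\[
Q(x,y;J)^2\le4\int_J\min\{1,|\xi(x,y)|^2\}\,d\mu_x .
\]
For $y\ne x$ we have $\xi^\Lambda(x,y)=-G^{\Lambda\setminus x}(y,y)\,b$, where $b=\sum_{u\sim x}\xi^{\Lambda\setminus x}(y,u)$ does not depend on $V(y)$. The average of $\min\{1,|\xi|^2\}$ over $V(y)$ is thus at most $\min\{1,C|b|/\lambda\}\le C|b|^s/\lambda$. By \eqref{eq:specav} and \eqref{eq:xi},
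\[
\sum_{y\ne x}\E\,Q(x,y;J)^2\le\frac C\lambda\sum_{u\sim x}\sum_y\Phi(y,u)\le\frac{CK}\lambda .
\]
As $\Lambda\uparrow\G$ the spectral measures converge weakly, and their total variation over the open set $J$ is lower semicontinuous. This proves \eqref{eq:loc}. Pure point spectrum follows by the RAGE theorem \cite{AWb}.

Finally let $g>4\|\varrho\|_\infty$. The above applies to $I=[-C_1,C_1]$ for any fixed $C_1$. For $|E|\ge C_1\lambda$, Lemma~\ref{lem:basic} shows that the bounded function $f(x)=\E|(v_x-\zeta)G^\Lambda(x,y)|^s$ satisfies $\E|G^\Lambda(x,y)|^s\le CC_1^{-1/2}f(x)/K$. Thus $f\le\delta_y+\frac12Pf$ if $C_1$ is large, and \eqref{eq:xi} holds at these energies too, with $q=\frac12$.\qed

\section{Resonances along paths}

In this section we prove Theorem~\ref{thm:deloc}, whose assumptions are in force throughout.

\subsection{Heuristics of the resonance mechanism}

Suppose that the absorption $B$ in \eqref{eq:AB} is negligible, so that $\psi_j=G(0,\gamma_j)$ is nearly real. The values $\psi_j$ can then replace the potentials on $\gamma$ as integration variables, as in the method of Kunz and Souillard \cite{KS}. Each step carries the weight $\lambda^{-1}\varrho(\epsilon)\,d\psi_j/|\psi_j|$. The ratio $\psi_j/\psi_{j-1}$ may have either sign and any modulus between $1/K$ and $K$. Summed over the $K$ directions, the weight of a step is thus $4\varrho(\epsilon)K\log K/\lambda=q(\epsilon)$. If $q(\epsilon)>1$, the mean number of paths along which $\psi$ does not decay grows exponentially.

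In \cite{AW13} such growth is exploited through a second moment bound. We use instead a deterministic bound on the number of paths. We ask that $\psi$ rise steeply at the end of $\gamma$, so that the small flux from $0$ is absorbed mostly there. At each vertex the continuation of $\gamma$ can then be recognized as the direction of largest absorption. Hence only few such paths can be present at once.

\subsection{Selection of parameters, and bounds on loops}

Let $\varrho_*:=\min_I\varrho$. By \eqref{eq:super} we can fix $\delta\in(0,\frac14]$, and then an integer $W\ge2$, such that
\be\label{eq:delta}
\frac{4(1-\delta)^3\varrho_*}{g}\ge e^\delta,\qquad\frac W\pi\sin\frac{\pi(1-\delta)}W\ge(1-\delta)^2 .
\ee
We set
\[
\kappa:=K^{1-\delta},\qquad r:=\lceil(\log K)^{3/2}\rceil,\qquad n:=2W+22,\qquad r_0:=r-n .
\]
Let $\Pi$ be the set of paths of length $r$ which start at $0$ and whose steps are distinct generators. Then $|\Pi|\ge(K-r)^r\ge K^r/2$.

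Assumption D is used through Tits' solution of the word problem \cite[Section 3.4]{Da}. It states that any word can be reduced by exchanging adjacent commuting letters and deleting adjacent equal ones, and that two reduced words for the same element differ only by exchanges. Consequently, paths with distinct steps are geodesic. Furthermore, if $m=\dist(x,y)$, then $p_k(x,y)=0$ unless $k-m$ is even and nonnegative, and
\be\label{eq:walk}
p_k(x,y)\le(k/K)^{(k+m)/2}.
\ee
Indeed, a walk from $x$ to $y$ consists of the $m$ letters of a fixed reduced word and $(k-m)/2$ pairs of equal letters. There are at most $k^m$ positions for the former, and at most $(kK)^{(k-m)/2}$ choices for the latter. Taking $k=\lfloor K/(2eq^2)\rfloor$ in \eqref{eq:etaq}, we find
\be\label{eq:etaexp}
\eta_q<e^{-cK}.
\ee

From now on $s$ is the exponent which Theorem~\ref{thm:AM} provides for a fixed $q_1\in(q_I,q)$. The next lemma is the only place where $\eta>\eta_q$ is used.

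\begin{lemma}\label{lem:loops}
For every geodesic path $\gamma$ of length at most $r$, with $m=|j-l|$:
\[
\E|G(\gamma_j,\gamma_l)|^s\le\frac CK\Big(\frac{qr}K\Big)^m,\qquad
\E\bar R_{jl}^{\,s}\le\begin{cases}C,&m=0,\\ C/K,&m=1,\\ CK(qr/K)^m,&m\ge2.\end{cases}
\]
\end{lemma}

\begin{proof}
Choose $k_0$ with $q^{2k_0}p_{2k_0}(0,0)\le\min\{\eta,e^{-cK}\}$. Since $p_{2k}(0,0)\ge K^{-k}$, we have $k_0>\sqrt K$. By the inequalities of Jensen and Cauchy--Schwarz, together with \eqref{eq:ward} and \eqref{eq:specav},
\[
\sum_up_{k_0}(x,u)\,\E|G^\Lambda(u,y)|^s\le\big(p_{2k_0}(0,0)\,\E\|G^\Lambda\delta_y\|^2\big)^{s/2}\le\big(p_{2k_0}(0,0)/\eta\big)^{s/2}\le q^{-sk_0}.
\]
Also, by transitivity and the spectral theorem, for $k\le k_0$:
\[
p_k(x,y)\le\langle\delta_0,|P|^k\delta_0\rangle\le p_{2k_0}(0,0)^{k/(2k_0)}\le q^{-k}.
\]
We insert these bounds in \eqref{eq:AM}, taken at $q_1$. As $q^s\to q>q_1$, we get for all $\Lambda,x,y$:
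\[
\E|G^\Lambda(x,y)|^s\le\frac CK\sum_{k\le\sqrt K}q^kp_k(x,y)+e^{-c\sqrt K}.
\]
Summing over the neighbors of $\gamma_j$ and $\gamma_l$ gives
\[
\E\bar R_{jl}^{\,s}\le CK\sum_{2\le k\le\sqrt K+2}q^kp_k(\gamma_j,\gamma_l)+K^2e^{-c\sqrt K}.
\]
For $m\le k\le\sqrt K+2$, the ratio of successive terms of the sequence $q^k(k/K)^{(k+m)/2}$ is at most $eq\sqrt{(k+1)/K}\le\frac12$. By \eqref{eq:walk}, each sum is thus at most twice the term with the smallest admissible $k$. In the second sum this is $k=2$, $k=3$ or $k=m$, in the three cases. The additive errors are smaller than $K^{-r-1}$, and can be absorbed.
\end{proof}

It follows that $\Im G$ changes by at most a polynomial factor across an edge.

\begin{lemma}\label{lem:edge}
If $x\sim y$, then $\ \PP\big(\Im G(y,y)>K^{14}\Im G(x,x)\big)\le C/K$.
\end{lemma}

\begin{proof}
Consider the path $(x,y)$. Up to probability $C/K$ we have $\bar R_{01}\le\frac12$, while $\bar R_{00}$, $\bar R_{11}$, $|V(x)|$ and $|V(y)|$ are at most $K$. Then $|G(x,y)|=|1-R_{01}|/|\det M|\ge K^{-7}$. By Lemma~\ref{lem:weak}, $|G(x,y)|\,\|G\delta_y\|\le\|G\delta_x\|$ up to probability $C/\lambda$. Now apply \eqref{eq:ward}.
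\end{proof}

\subsection{A conditional proof of the criterion}

\begin{definition}\label{def:Omega}
For $\gamma\in\Pi$, the \emph{weak absorption event} $\Omega_\gamma$ consists of the following conditions on the potential off $\gamma$:
\begin{enumerate}[(i)]
\item $\bar R_{jj}\le K$, and $\bar R_{jl}\le K^{-\delta/2}\kappa^{1-|j-l|}$ for all $j\ne l$;
\item $|\chi_l(u)|\,\|\widehat G\delta_u\|\le K\chi_*$ for all $l$ and all $u\notin\gamma$ adjacent to $\gamma$;
\item $\max_{l\ge r-6}\|\chi_l\|\ge K^{-4}\chi_*$;
\item $\eta\,\chi_*^2\le K^{6-r}$.
\end{enumerate}
\end{definition}

The first two conditions are typical. The last two say that the absorption is very weak along all of $\gamma$, and is not much smaller near the end than elsewhere. The key step is:

\begin{theorem}\label{thm:key}
$\displaystyle\frac1{|\Pi|}\sum_{\gamma\in\Pi}\PP(\Omega_\gamma)\le K^Ce^{-\delta r}$.
\end{theorem}

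\begin{proof}[Proof of Theorem~\ref{thm:deloc}, given Theorem~\ref{thm:key}]
Let $p:=\PP\big(\Im G(0,0)<e^{-(\log K)^3}\big)$. For a path $\gamma$ of length $r$, let $\mathcal M_\gamma$ be the event
\[
\max_j\ \Im G(\gamma_j,\gamma_j)=\Im G(\gamma_r,\gamma_r)\le K^{-r}.
\]
Choose uniformly a path from $0$ with $2r$ distinct steps. By Lemma~\ref{lem:edge}, and since $29\,r\log K\le(\log K)^3$, with probability at least $p-Cr/K$ one has $\Im G(x,x)\le K^{-r}$ at all of its vertices. A vertex at which $\Im G(x,x)$ is maximal lies at distance at least $r$ from one of the two ends. Hence $\mathcal M$ occurs for one of $2r+1$ specified subpaths of length $r$, traversed forward or backward. After a translation each of these is uniformly distributed in $\Pi$. Therefore
\be\label{eq:record}
p-\frac{Cr}K\le\frac{2r+1}{|\Pi|}\sum_{\gamma\in\Pi}\PP(\mathcal M_\gamma).
\ee

We claim that $\PP(\mathcal M_\gamma\setminus\Omega_\gamma)\le K^{-\delta/3}$. By Lemma~\ref{lem:loops} and Markov's inequality, (i) fails with probability at most $Cr^4K^{-\delta/2}$. By Lemma~\ref{lem:weak}, applied in $\G\setminus\gamma$ to the vectors $T\delta_{\gamma_l}$ with $t=K$, (ii) fails with probability at most $Cr^2/\lambda$. Up to a further probability $Cr/K$, for all $j$ and $m$:
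\[
|V(\gamma_j)|\le K,\qquad|G(\gamma_r,\gamma_{r-m})|\le K^{-m/2}.
\]
Suppose that all these bounds hold and that $\mathcal M_\gamma$ occurs. The absolute row sums of $M$ are then at most $K^3$. By \eqref{eq:fesh}, $\chi_l=\sum_jM_{lj}G\delta_{\gamma_j}$, so that $\chi_*\le K^3\|G\delta_{\gamma_r}\|$. This implies (iv). It also implies
\[
K^{-3}\chi_*\le\|G\delta_{\gamma_r}\|\le\sum_{m=0}^rK^{-m/2}\|\chi_{r-m}\|\le2\max_{l\ge r-6}\|\chi_l\|+2K^{-7/2}\chi_*,
\]
and hence (iii). This proves the claim.

Since $r/\log K\to\infty$, Theorem~\ref{thm:key} and \eqref{eq:record} now give $p\le K^{-\delta/4}$.
\end{proof}

\subsection{Resonant profiles}

Fix $\gamma\in\Pi$, and fix the potential off $\gamma$ so that $\Omega_\gamma$ holds. Let $\mathcal P_0$ be the set of $\psi\in\R^{r+1}$ with
\be\label{eq:profile}
\begin{aligned}
\kappa^{-1}&<|\psi_j/\psi_{j-1}|<\kappa&&\text{for }1\le j\le r,\\
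1&<|\psi_j|<K^W&&\text{for }j<r_0,\\
e^{-1}&<|\psi_j|\,K^{-W-(j-r_0)/2}<1&&\text{for }j\ge r_0 .
\end{aligned}
\ee
For $j>r_0$ the first condition follows from the last. To $\psi\in\mathcal P_0$ we associate
\[
J_i:=\sum_{l\ge i}\psi_l\chi_l\in\ell^2(\G),\qquad J_*:=\max_l|\psi_l|\,\|\chi_l\| ,
\]
and we let $\mathcal P:=\{\psi\in\mathcal P_0:\|J_0\|\ge J_*\}$. We write $\mathbf e_0:=(1,0,\dots,0)$.

\begin{definition}
The \emph{resonance event} $\mathcal R_\gamma$ occurs if $\Omega_\gamma$ holds, $A$ is invertible, and $A^{-1}\mathbf e_0\in\mathcal P$.
\end{definition}

\begin{lemma}\label{lem:profile}
For $\psi\in\mathcal P_0$ there is a unique choice of $(v_{\gamma_j})_{j=0}^r$ for which $A\psi=\mathbf e_0$. For this choice:
\begin{enumerate}[(a)]
\item $|v_{\gamma_j}-E|\le2K$ for all $j$.
\item $|\det A|\ge K^{-C}$, and $\|A_j^{-1}\|\le K^C$ for $-1\le j<r$.
\item For $0\le j<l\le r$,
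\[
\sum_{l'>j}(A_j^{-1})_{ll'}\,\chi_{l'}=-\psi_l\sum_{i=j+1}^l\frac{J_i+J_i'}{\psi_{i-1}\psi_i},
\]
with vectors $J_i'$, depending on $j$, which satisfy $\|J_i'\|\le K^{-\delta/3}J_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $j$th equation in $A\psi=\mathbf e_0$ determines $v_{\gamma_j}$. By condition (i) and \eqref{eq:profile},
\[
|v_{\gamma_j}-E|\le K+1+2\kappa+rK^{-\delta/2}\kappa\le2K .
\]
For the other assertions we use the ground state transformation. For $f\in\R^{r+1}$ put $(\nabla f)_i=f_i-f_{i-1}$, $1\le i\le r$. Since $A\psi=\mathbf e_0$,
\be\label{eq:gs}
\langle\psi f,A\,\psi f\rangle=\psi_0f_0^2-\sum_{j<l}A_{jl}\psi_j\psi_l\,(f_l-f_j)^2=\psi_0f_0^2-\langle\nabla f,S\,\nabla f\rangle,
\ee
where $S_{ii'}$ is the sum of $A_{jl}\psi_j\psi_l$ over $j<\min\{i,i'\}$ and $l\ge\max\{i,i'\}$. The hopping terms contribute to $S$ the diagonal matrix $\Delta$ with entries $\psi_{i-1}\psi_i$. Whenever $j<i'\le l$, condition (i) and \eqref{eq:profile} give
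\[
|R_{jl}\psi_j\psi_l|\le K^{-\delta/2}\kappa^{1-(l-j)}\kappa^{(i'-1-j)+(l-i')}|\psi_{i'-1}\psi_{i'}|=K^{-\delta/2}|\psi_{i'-1}\psi_{i'}| .
\]
Hence $S=(1+\mathcal E)\Delta$, where all entries of $\mathcal E$ have modulus at most $r^2K^{-\delta/2}$. The same holds for the restriction $S_j$ of $S$ to the indices larger than $j$.

The map $f\mapsto(f_0,\nabla f)$ has determinant one, and its inverse has norm at most $r+1$. Thus \eqref{eq:gs} yields
\[
|\det A|=|\det(1+\mathcal E)|\,/\,|\psi_r|\ge K^{-C},
\]
and also $\|A^{-1}\|\le K^C$, because $1\le|\psi_j|\le K^C$. The bound for $A_j$, $j\ge0$, follows by restricting \eqref{eq:gs} to those $f$ which vanish on $\{0,\dots,j\}$.

For such $f$, now with values in $\ell^2(\G)$, polarization of \eqref{eq:gs} and summation by parts show that the equation $A_j(\psi f)=(\chi_l)_{l>j}$ is equivalent to $-S_j\nabla f=(J_i)_{i>j}$. Its solution is $\Delta\nabla f=-(1+\mathcal E_j)^{-1}J$. The absolute row sums of $(1+\mathcal E_j)^{-1}-1$ are at most $2r^3K^{-\delta/2}$, and $\|J_i\|\le(r+1)J_*$. This proves (c).
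\end{proof}

\subsection{Lower bound on the mean number of resonant paths}

\begin{lemma}\label{lem:lower}
For every $\gamma\in\Pi$: $\ \PP(\mathcal R_\gamma)\ge K^{-C}e^{\delta r}K^{-r}\,\PP(\Omega_\gamma)$.
\end{lemma}

\begin{proof}
We condition on the potential off $\gamma$, within $\Omega_\gamma$. The map $\psi\mapsto(v_{\gamma_j})$ of Lemma~\ref{lem:profile} is smooth. It is injective, since $\psi=A^{-1}\mathbf e_0$. Differentiation of $A\psi=\mathbf e_0$ gives $\psi_j\,dv_{\gamma_j}=-(A\,d\psi)_j$, so its Jacobian has modulus $|\det A|/\prod_j|\psi_j|$. By part (a) and the continuity of $\varrho$ near $I$, we have $\varrho(v_{\gamma_j}/\lambda)\ge(1-\delta)\varrho_*$. The conditional probability of $\mathcal R_\gamma$ is therefore at least
\be\label{eq:KS}
K^{-C}\Big(\frac{(1-\delta)\varrho_*}\lambda\Big)^{r}\int_{\mathcal P}\prod_{j=0}^r\frac{d\psi_j}{|\psi_j|}.
\ee

Consider two profiles which differ only in the sign of $\psi_l$, at the first index $l$ where $J_*$ is attained. By the triangle inequality, one of them has $\|J_0\|\ge J_*$. So the integral over $\mathcal P$ is at least half of that over $\mathcal P_0$.

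To estimate the latter we use the variables $h_j=\log|\psi_j|/\log K$ and the operator
\[
(\mathcal Kf)(h):=\int_0^W\one_{|h-h'|<1-\delta}\,f(h')\,dh',\qquad0\le h\le W .
\]
The function $f(h)=\sin(\pi h/W)$ is nonpositive on $[-1,0]\cup[W,W+1]$. Hence, on $[0,W]$,
\[
\mathcal Kf\ge\frac{2W}\pi\sin\frac{\pi(1-\delta)}W\;f\ge2(1-\delta)^2f .
\]
Since also $\mathcal Kf\ge c>0$ there, we obtain $\mathcal K^{r_0}1\ge c\,[2(1-\delta)^2]^{r_0-1}$. Each coordinate contributes a factor $2$ for its sign, and for $j\ge r_0$ the integral over the modulus equals one. Thus
\[
\int_{\mathcal P_0}\prod_j\frac{d\psi_j}{|\psi_j|}\ge2^{r+1}(\log K)^{r_0}\min\mathcal K^{r_0}1\ge K^{-C}\big(4(1-\delta)^2\log K\big)^r .
\]
The claim follows from \eqref{eq:KS} and \eqref{eq:delta}.
\end{proof}

\subsection{The enabling upper bound on the number of resonant paths}

\begin{lemma}\label{lem:upper}
For every realization of the potential, $\mathcal R_\gamma$ occurs for at most $K^{2n}$ paths $\gamma\in\Pi$.
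\end{lemma}

\begin{proof}
We show that if $\mathcal R_\gamma$ occurs, then for $0\le j<r_0-n$ the vertex $\gamma_{j+1}$ is determined by $\gamma_0,\dots,\gamma_j$ through the following rule:
\begin{quote}
among the neighbors $u\notin\{\gamma_0,\dots,\gamma_j\}$ of $\gamma_j$ which satisfy $|G(0,u)|\ge\frac12$, it is the unique one which maximizes $\|G_j\delta_u\|$.
\end{quote}
This fixes all but the last $2n$ steps, and so proves the lemma.

Let $\psi=A^{-1}\mathbf e_0$. By \eqref{eq:AB} and (iv), $\|B\|\le K^{7-r}$. In view of Lemma~\ref{lem:profile}(b), all the differences $M_j^{-1}-A_j^{-1}$, $j\ge-1$, are smaller than any fixed power of $1/K$. In particular
\be\label{eq:Gpsi}
\tfrac12|\psi_l|\le|G(0,\gamma_l)|\le2|\psi_l|\qquad\text{for all }l,
\ee
so that $\gamma_{j+1}$ is among the candidates.

\smallskip
\noindent\emph{1. The absorption along the path.} By (iii), \eqref{eq:profile} and the choice of $n$, we have $J_*\ge K^{2W+3}\chi_*$. Thus
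\[
Z:=J_*/|\psi_j|\ge K^{W+3}\chi_*,\qquad\|J_{j+1}\|\ge\|J_0\|-rK^W\chi_*\ge\tfrac34J_* .
\]
We use \eqref{eq:fesh} and Lemma~\ref{lem:profile}(c). Replacing $M_j$ by $A_j$ causes an error of norm at most $\chi_*$. For $j<i\le l$ we have $\|J_i\|\le(r+1)J_*$ and $|\psi_l\psi_j|\le\kappa^{l-j-1}|\psi_{i-1}\psi_i|$. It follows that
\be\label{eq:right}
\|G_j\delta_{\gamma_{j+1}}\|\ge Z/2,\qquad\|G_j\delta_{\gamma_l}\|\le3r^2\kappa^{l-j-1}Z\quad\text{for }l>j .
\ee

\smallskip
\noindent\emph{2. The absorption in other directions.} Let $u\ne\gamma_{j+1}$ be a candidate. Then $u\notin\gamma$, as $\gamma$ is geodesic. By \eqref{eq:fesh} and \eqref{eq:Gpsi},
\[
\tfrac12\le|G(0,u)|\le2\sum_l|\psi_l|\,|\chi_l(u)| .
\]
For $l\ge r_0$, condition (i) gives
\[
|\psi_l|\,|\chi_l(u)|\le K^W\kappa^{l-r_0}\kappa^{1-(l-j)}\le K^W\kappa^{-n}\le K^{-11}.
\]
Hence $|\chi_l(u)|\ge K^{-W-1}$ for some $l<r_0$. Condition (ii) then implies $\|\widehat G\delta_u\|\le K^{W+2}\chi_*\le Z/K$. Finally, by \eqref{eq:fesh}, (i) and \eqref{eq:right},
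\[
\|G_j\delta_u\|\le\|\widehat G\delta_u\|+\sum_{l>j}\bar R_{jl}\,\|G_j\delta_{\gamma_l}\|\le\big(K^{-1}+3r^3K^{-\delta/2}\big)Z<Z/2 .
\]
Comparison with \eqref{eq:right} establishes the rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Lemmas~\ref{lem:lower} and~\ref{lem:upper} give
\[
K^{-C}e^{\delta r}K^{-r}\sum_{\gamma\in\Pi}\PP(\Omega_\gamma)\le\sum_{\gamma\in\Pi}\PP(\mathcal R_\gamma)\le K^{2n}.
\]
Here $n$ does not depend on $K$, and $|\Pi|\ge K^r/2$.
\end{proof}

\section{Spectral and dynamical consequences}

Throughout this section $\vartheta:=e^{-(\log K)^3}$.

\subsection{The case of non-amenable graphs}

We use the following principle \cite[Proposition 2.2]{AW13}, which rests on \cite{SW} and holds on any graph. Suppose that for almost every $E$ in an interval one has $\Im G(x,x;E+i0)>0$ almost surely, at all $x$. Then the spectrum in this interval is almost surely purely \emph{ac}.

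\begin{proof}[Proof of Corollary~\ref{cor:ac}]
Since $p_{2k}(0,0)\le(\|T\|/K)^{2k}$, we have $\eta_q=0$, and $\G$ is infinite. For $x\sim y$, the function $G(x,y;\cdot)$ is the Stieltjes transform of a signed measure whose first moment equals one. It is therefore not identically zero, and its boundary values are nonzero almost everywhere. By Fubini's theorem, for almost every $E$ all boundary values exist almost surely, and $G(x,y;E+i0)\ne0$ on all edges.

Fix such an $E\in\lambda I$. Theorem~\ref{thm:deloc} gives $\PP(\Im G(0,0;E+i0)\ge\vartheta)>0$. It remains to establish a zero-one law, of a kind known from \cite{JL}. By Lemma~\ref{lem:weak} and \eqref{eq:ward}, for all $\eta,t>0$:
\[
\PP\big(|G(x,y)|^2\,\Im G(y,y)>t^2\Im G(x,x)\big)\le C/t .
\]
Let $\eta\downarrow0$, and then $t\to\infty$. We find that, almost surely, the positivity of $\Im G(y,y;E+i0)$ implies that of $\Im G(x,x;E+i0)$ at the neighbors $x$ of $y$, and hence at all sites. The event of positivity is thus invariant under the group, up to a null set. By ergodicity it has probability one, and the quoted principle applies. As the density of $\mu_0$ is positive almost everywhere in $\lambda I$, this interval lies in the spectrum.
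\end{proof}

\subsection{The hypercube and the lattice}

Fix $\eta\in(\eta_q,1]$, and let
\[
\mathcal S_x:=\{E\in\lambda I:\ \Im\sigma_x(E+i\eta)\ge\vartheta\}.
\]
This set does not depend on $V(x)$. We have $\Im\sigma_x=\Im G(x,x)/|G(x,x)|^2$ and $\PP(|G(x,x)|>1)\le C/\lambda$. Theorem~\ref{thm:deloc} and \eqref{eq:specav} therefore imply
\be\label{eq:bad}
\E\,\mu_x(\lambda I\setminus\mathcal S_x)\le CK^{-a}.
\ee
On the other hand, for $E\in\mathcal S_x$:
\be\label{eq:good}
\mu_x([E-\eta,E+\eta])\le2\eta\,\Im G(x,x;E+i\eta)\le2\eta/\vartheta .
\ee

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
The spectrum is almost surely simple, since the discriminant of $H$ is a nonzero polynomial in the potentials. The first assertion then follows from \eqref{eq:loc} and
\[
\sum_{E_j\in\lambda I}\big(1-m_1(\psi_j)\big)\le\sum_{E_j\in\lambda I}\sum_x\sum_{y\ne x}|\psi_j(x)\psi_j(y)|^2\le\sum_x\sum_{y\ne x}Q(x,y;\lambda I)^2 .
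\]
For the second one take $\eta=2\eta_q$ and $N=\vartheta^2/\eta$. By \eqref{eq:good},
\[
m_N(\psi_j)\le2\vartheta+\sum_x|\psi_j(x)|^2\,\one_{E_j\notin\mathcal S_x}.
\]
Summing over $E_j\in\lambda I$ and using \eqref{eq:bad}, we obtain the asserted bound with $N$ in place of $2^{Dd}$. By \eqref{eq:etaexp}, $N\ge2^{Dd}$ for some $D>0$.

For the explicit value we use the spectral representation
\[
p_{2k}(0,0)=2^{-d}\sum_{j=0}^d\binom dj\Big(1-\frac{2j}d\Big)^{2k}\le2^{1-d}\big(1+e^{-4k/d}\big)^d .
\]
If $b:=\frac12\log q<\frac12$, the choice $k=\lceil\frac d4\log\frac{1-b}b\rceil$ yields $\eta_q\le2q^2\,2^{-d(1-h_2(b))}$. It remains to take $q$ close enough to $q_I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dyn}]
By \eqref{eq:bad} we may replace $\one_{\lambda I}(H)\delta_0$ by $\phi=\one_{\mathcal S_0}(H)\delta_0$. By \eqref{eq:good}, the spectral measure $\mu_\phi$ gives mass at most $2\eta/\vartheta$ to every interval of length $\eta$. We now follow a standard argument, cf.\ \cite{La}. For each $y$ there is $f_y$ of norm at most one in $L^2(\mu_\phi)$ such that $\langle\delta_y,e^{-i\tau H}\phi\rangle=\int e^{-i\tau E}f_y\,d\mu_\phi$. We bound $\one_{[0,t]}(\tau)$ by $e^{1-\tau^2/t^2}$ and apply Schur's test. For $t\ge1/\eta$ this gives
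\[
\frac1t\int_0^t|\langle\delta_y,e^{-i\tau H}\phi\rangle|^2d\tau\le C\sup_E\int e^{-t^2(E-E')^2/4}\mu_\phi(dE')\le C\eta/\vartheta .
\]
The sum over $y\in U$ is at most $C\vartheta$, which proves the first assertion.

On $\Z^d$, Fourier transformation and the bound $1-\cos\theta\ge2\theta^2/\pi^2$ give
\[
p_{2k}(0,0)\le2\Big(\int_{-\pi}^\pi e^{-2k(1-\cos\theta)/d}\,\frac{d\theta}{2\pi}\Big)^d\le2\Big(\frac{\pi d}{16k}\Big)^{d/2}.
\]
With $k=\lceil d/(4\log q)\rceil$ we get $\eta_q\le2q^2(\frac{e\pi}4\log q)^{d/2}$. Since $e\pi/4<3$, and in view of \eqref{eq:etaexp}, the choice $\eta=2\eta_q$ has the stated property.
\end{proof}

\appendix
\bigskip
\noindent{\Large\bf Appendix}

\section{Single-site estimates}

\subsection{Fractional moments}

Here $V$ has density $\varrho$, $s\in[\frac12,1)$, and $w(\alpha):=(1+|\alpha|)^{-s}$. The first lemma is a form of the decoupling estimate of \cite{AM}.

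\begin{lemma}\label{lem:basic}
For all $\alpha,\beta\in\C$, with constants which depend only on $\varrho$:
\[
\E|V-\alpha|^{-s}\le\frac C{1-s}\,w(\alpha),\qquad\E\frac{|V-\beta|^s}{|V-\alpha|^s}\ge c\,\frac{w(\alpha)}{w(\beta)}.
\]
\end{lemma}

\begin{proof}
Either $|V-\alpha|\ge|\alpha|/2$, or $|V|\ge|\alpha|/2$. The latter has probability at most $C/(1+|\alpha|)$. Hence, for every $L\ge1$,
\be\label{eq:far}
\E\big[|V-\alpha|^{-s};\ |V-\alpha|\ge1/L\big]\le CL\,w(\alpha).
\ee
Where $|v-\alpha|\le1$ we have $\varrho(v)\le C(1+|\alpha|)^{-2}$. Together with \eqref{eq:far} for $L=1$, this gives the first bound.

For the second one, choose $c_1$ and $C_1$, independent of $\alpha$ and $\beta$, so that the event
\be\label{eq:typ}
|V|\le C_1,\qquad|V-\beta|\ge c_1,\qquad|V-\alpha|\ge c_1
\ee
has probability at least $\frac12$. On it, $|V-\beta|\ge c(1+|\beta|)$ and $|V-\alpha|\le C(1+|\alpha|)$.
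\end{proof}

The next lemma produces the constant $4$, and also the dependence on the energy. For $\zeta=\lambda\epsilon+i\eta$ with $\epsilon\in I$ and $0<\eta\le1$, put
\[
w_L(\alpha):=\E\Big[\frac{|V-\zeta/\lambda|^s}{|V-\alpha|^s};\ |V-\alpha|\ge1/L,\ |V-\zeta/\lambda|\le L\Big].
\]

\begin{lemma}\label{lem:cut}
Let $q>q_I$. There are $\nu\in(0,1]$ and $L\ge1$ such that, with $s=1-\nu/\log\lambda$, for all $\alpha\in\C$ one has $w_L(\alpha)\ge cw(\alpha)$ and
\be\label{eq:cut}
\lambda^{-s}\,\E\big[|V-\alpha|^{-s};\ |V-\alpha|\ge\lambda^{-2}\big]\le\frac qK\,w_L(\alpha).
\ee
\end{lemma}

\begin{proof}
The event \eqref{eq:typ} shows that $w_L\ge c_0w$ for all large $L$, with $c_0$ independent of $L$. Let $m(\alpha)$ be the supremum of $\varrho(v)$ over real $v$ with $|v-\alpha|\le1/L$, or zero if there is no such $v$. We have $\lambda^{-s}=e^\nu/\lambda$ and
\[
\int_{-1}^1\min\{\lambda^2,|t|^{-1}\}\,dt=2+4\log\lambda .
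\]
With \eqref{eq:far}, it follows that $K$ times the left side of \eqref{eq:cut} is at most
\[
\Big(\frac{4e^\nu}g+o(1)\Big)m(\alpha)+o(1)\,w(\alpha)\qquad(K\to\infty).
\]
Choose $\varrho'>\max_I\varrho$ and $\nu$ such that $4e^\nu\varrho'/g<q$. It suffices to find $L$ such that $m(\alpha)\le\varrho'w_L(\alpha)$ for all $\alpha$ and all large $K$. We distinguish three cases, in terms of a small number $\theta>0$.

\emph{Case $|\alpha-\epsilon|\le\theta$.} For $L\ge1/\theta$ we have $m(\alpha)\le\sup\{\varrho(v):\dist(v,I)\le2\theta\}$, which tends to $\max_I\varrho$ as $\theta\downarrow0$. Restricting the average to $\sqrt\theta\le|V-\epsilon|\le L-1$ shows that $w_L(\alpha)\ge1-C\sqrt\theta-C/L$. This settles the case for small $\theta$, which we now fix.

\emph{Case $m(\alpha)\le c_0\varrho'w(\alpha)$.} The claim follows from $w_L\ge c_0w$.

\emph{The remaining case.} Since $m(\alpha)\le C(1+|\alpha|)^{-2}$, we now have $|\alpha|\le C$ and $m(\alpha)\ge c$, with constants independent of $L$. By piecewise continuity, $\varrho\ge c/2$ on an interval of length $t\le\theta/4$ which has an endpoint within distance $1/L$ of $\alpha$. Here $t>0$ can be chosen independently of $\alpha$ and $L$. For large $L$ one has $|v-\epsilon|\ge\theta/2$ on this interval, and so
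\[
w_L(\alpha)\ge c'\theta\int_{2/L}^t\tau^{-s}\,d\tau .
\]
As $K\to\infty$ the integral tends to $\log(tL/2)$. If $L$ is large enough, $w_L(\alpha)$ thus exceeds $\|\varrho\|_\infty/\varrho'$.
\end{proof}

\subsection{A weak-$L^1$ bound}

\begin{lemma}\label{lem:weak}
For every $\Lambda\subset\G$, $u\in\Lambda$, non-random $\phi\in\ell^2(\G)$, $\zeta\in\C^+$ and $t>0$:
\[
\PP\Big(|(G^\Lambda\phi)(u)|\,\|G^\Lambda\delta_u\|>t\,\|G^\Lambda\phi\|\Big)\le\frac{8\|\varrho\|_\infty}{\lambda t}.
\]
\end{lemma}

\begin{proof}
We condition on the potential off $u$. Put $z=v_u-\sigma_u^\Lambda$, $\xi=\xi^\Lambda(u,\cdot)$ and $b=\sum_y\xi(y)\phi(y)$. By \eqref{eq:rank1},
\[
G^\Lambda\delta_u=\xi/z,\qquad(G^\Lambda\phi)(u)=b/z,\qquad G^\Lambda\phi=G^{\Lambda\setminus u}\phi+b\,\xi/z .
\]
We may assume $b\ne0$. Projecting on $\xi$, we find $\|G^\Lambda\phi\|\ge|b|\,\|\xi\|\,|z^{-1}+\beta|$ for some $\beta\in\C$ which does not depend on $v_u$. The event in question thus implies $|z|\,|1+\beta z|<1/t$. If $|\beta z|\le\frac12$, this gives $|z|<2/t$. Otherwise it gives $|z+\beta^{-1}|<2/t$. So $v_u$ is confined to two intervals, each of length at most $4/t$.
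\end{proof}

\end{document}
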